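\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\FS}{\mathcal S}
\newcommand{\HH}{\mathbb H}
\newcommand{\st}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\pf}{\medskip\noindent{\bf Proof}: }
\newcommand{\QED}{\begin{flushright}Q.E.D.\end{flushright}}
\title{\bf The long time behavior of the Yamabe flow on CR manifolds of dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We classify the solutions of the normalized Yamabe flow on an arbitrary closed $CR$ three-manifold, embeddable or not. Every solution satisfies a Harnack inequality. It either converges, or its volume concentrates equally at finitely many separated points, where a matrix built from the mass and the Green function is nonpositive. Every configuration at which this matrix is negative definite occurs, and we find the exact blow-up rate there. Consequently, when the Yamabe constant is positive, the flow always converges on a $CR$ structure and on all nearby ones if and only if the mass is everywhere positive.
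\end{abstract}

\section{Introduction}

Let $(M,J)$ be a closed connected strictly pseudoconvex $CR$ manifold of dimension 3, with a fixed contact form $\hat\theta$. For a contact form $\theta=u^2\hat\theta$ of volume one, let $W$ be its Tanaka-Webster curvature and $w$ the mean value of $W$. The normalized Yamabe flow is
\begin{equation}\label{flow}
\partial_t\theta=-2(W-w)\theta .
\end{equation}
Chang and Cheng [CC] introduced the flow in the expectation that it would converge to a form of constant curvature. They proved a Harnack estimate for spherical $J$ and torsion-free initial data of positive curvature, and convergence in that setting was obtained in [CCW]. The flow converges if the $CR$ Yamabe constant $Y$ is nonpositive ([Z],[SW]). If $Y>0$, it exists for all time ([Ho]), and it converges when $M$ is embeddable ([Ho],[HSW], using the positive mass theorem of [CMY1],[T]).

In dimension 3, however, a $CR$ structure need not be embeddable and its mass can be negative ([CMY2]). Afeltra, Ho and Pinamonti [AHP] recently found a divergent solution on Rossi spheres near the standard sphere. In this paper we describe all solutions on all closed $CR$ three-manifolds. From now on we assume $Y>0$, and nothing else. Our first result is a Harnack inequality for the conformal factor.

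\st{Theorem A} {\it For every solution $\theta=u^2\hat\theta$ of (\ref{flow}) there is a constant $C$ such that, for all $t\ge0$,
\begin{equation}\label{harnack}
\sup_Mu\cdot\inf_Mu\le C,\qquad \sup_Mu\le C\sqrt{1+t}.
\end{equation}
Moreover $W$ converges uniformly to a positive constant $w_\infty$.}

\medskip
Let $G$ be the Green function of the $CR$ Yamabe operator, normalized so that $G(x,\cdot)=\rho^{-2}+m(x)+O(\rho)$ in $CR$ normal coordinates at $x$ (see section 3). The mass $m(x)$ is a positive multiple of the $p$-mass of [CMY1]. For a configuration $p=(p_1,\dots,p_k)$ of distinct points, define the symmetric matrix $\MM(p)$ by
\[
\MM_{ii}=m(p_i),\qquad \MM_{ij}=G(p_i,p_j)\quad(i\ne j).
\]
In section 5, we prove Theorem A and the following classification.

\st{Theorem B} {\it Every solution of (\ref{flow}) is of exactly one of the following types.

(i) It converges smoothly to a contact form of constant curvature.

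(ii) The measure $\theta\wedge d\theta$ converges to $\frac1k\sum_{i=1}^k\delta_{p_i}$, where the $p_i$ are distinct and $\MM(p)$ is negative definite. The maximum of $u$ near $p_i$ is asymptotic to $\sqrt t/\beta_i$, where $\beta$ is the unique positive solution of
\begin{equation}\label{beta}
\beta_i\,(\MM(p)\beta)_i=-\frac{\pi}{256},\qquad i=1,\dots,k .
\end{equation}

(iii) We have $\sup u\to\infty$ and $\sup u=o(\sqrt t)$. For some $k\ge1$, every weak limit of $\theta\wedge d\theta$ is $\frac1k\sum_{i=1}^k\delta_{p_i}$, where the $p_i$ are distinct and the largest eigenvalue of $\MM(p)$ is zero.

In cases (ii) and (iii), $w_\infty=4\pi\sqrt k$. Up to an error tending to zero in the Folland-Stein norm, $u$ is then a sum of $k$ standard bubbles of comparable heights, whose centers stay a definite distance apart.}

\medskip
So bubbles never form towers or clusters, and they never leave a nonzero weak limit behind. For $k=1$, the rate in (ii) is $\sup u\sim16\sqrt{|m(p)|\,t/\pi}$. In section 6, we prove a converse and deduce a criterion for convergence.

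\st{Theorem C} {\it If $\MM(p)$ is negative definite, there is a solution of type (ii) which blows up exactly at $p_1,\dots,p_k$. The initial forms giving type (ii) with $k=1$ form an open set in the $C^\infty$ topology.}

\st{Theorem D} {\it If $m>0$ everywhere, every solution of (\ref{flow}) converges. If $m<0$ somewhere, the solutions diverge for a nonempty open set of initial forms. If $\min m=0$, then $J$ is a $C^\infty$ limit of structures of the second kind. Hence all solutions converge, for $J$ and for all structures near $J$, if and only if $m>0$ everywhere.}

\medskip
The first assertion of Theorem D is essentially the theorem of [HSW], which follows Brendle [Br]. In section 7, we show by examples that every $k$ occurs in (ii). Thus both inequalities in Theorem A are sharp. Two borderline questions remain open. In case (iii) we do not prove that the points converge, and we do not decide whether this case occurs on a given manifold with $\min m=0$.

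We remark that matrices like $\MM$ go back to Bahri's critical points at infinity [B], which Gamara [G] carried over to $CR$ manifolds. The observation that the most concentrated bubble is flattened by all the others also comes from that theory. In Euclidean domains, solutions with several bubbles were constructed under a condition on such a matrix, in [CPM] for the critical heat equation and in [SWZ] for critical fast diffusion. Jin and Xiong [JX] classified the solutions of the latter equation below the energy of two bubbles. Chen and Ma [CM] give a convergence criterion for a Riemannian Yamabe-type flow, using projected bubbles as we do. Our proof of Theorem C uses the shooting method familiar from [CoMM]. The main step here is an estimate for one bubble in an arbitrary environment (Lemma 4.1). Together with the decay of the energy, it bounds a Harnack quantity for all time, with no restriction on the initial energy.

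\section{Basic facts about the flow}

We use the conventions of [CC], so that $d\theta=i\theta^1\wedge\theta^{\bar1}$ and $\Delta_bf=f_{,1\bar1}+f_{,\bar11}$. Unless stated otherwise, operators, integrals and the Carnot-Carath\'eodory distance $d$ refer to $\hat\theta$ and $\hat\theta\wedge d\hat\theta$. Small balls $B(x,r)$ have volume comparable to $r^4$. We write $f\lesssim g$ for $f\le Cg$, and $f\asymp g$ if also $g\lesssim f$.

Let $L=-4\Delta_b+\hat W$. The curvature of $u^2\hat\theta$ is $u^{-3}Lu$. Since $Y>0$, the formula $\|f\|^2=\int fLf$ defines a norm on the Folland-Stein space $\FS$, and $Y\|f\|_4^2\le\|f\|^2$. Hence $\|L^{-1}g\|\lesssim\|g\|_{4/3}$. We take from [Ho] that (\ref{flow}) has a unique smooth solution for all $t\ge0$. As usual, it depends continuously on the initial form on compact time intervals. Since $dw/dt=-2\int(W-w)^2u^4$, the function $w$ decreases to a limit $w_\infty\ge Y$.

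It is convenient to normalize differently. Define $\ell(t)>0$ by
\[
\ell(t)^{-2}=2\int_t^\infty\exp\Big(-2\int_t^{t'}w\Big)dt' .
\]
Then $d\ell/dt=(\ell^2-w)\ell$ and $\ell^2\to w_\infty$. Put $v=\ell u$ and $s=\int_0^t\ell^2$, and denote $d/ds$ by a prime. Then
\begin{equation}\label{v}
(v^3)'=3(v^3-Lv),\quad\mbox{that is,}\quad v'=-hv,\quad h=v^{-3}Lv-1=\ell^{-2}W-1 .
\end{equation}
Conversely, any smooth $v_0>0$ gives a solution $v=\ell u$ of (\ref{v}), by solving the equation for $\ell$ with $\ell(0)=\|v_0\|_4$. It exists as long as $\|v\|_4$ stays in a compact subset of $(0,\infty)$. Set
\[
F(v)=\frac12\|v\|^2-\frac14\int v^4,\qquad D=\int h^2v^4 .
\]
Along (\ref{v}) we have $F(v)'=-D$. By H\"older's inequality,
\begin{equation}\label{grad}
\|Lv-v^3\|_{4/3}\le D^{1/2}\|v\|_4 .
\end{equation}
In this section and in section 5, $v$ is the solution with $\ell^2\to w_\infty$. For it,
\[
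e(s):=F(v(s))-\tfrac14w_\infty^2=\int_s^\infty D<\infty .
\]

\st{Lemma 2.1} {\it We have $D\to0$, and $\sup_M|h(s)|\lesssim D(s-1)^{1/2}$ for large $s$.}

\pf In this proof, operators and integrals refer to $v^2\hat\theta$, whose curvature is $1+h$. We have $h'=4\Delta_bh+2(1+h)h$ (cf. (2.7) in [CC]), and the volume form changes at the rate $-4h$. So for $p\ge2$,
\[
\Big(\int|h|^p\Big)'=-\frac{16(p-1)}p\int\big|\nabla_b|h|^{p/2}\big|^2+2p\int|h|^p+(2p-4)\int|h|^ph .
\]
For $p=2$ this gives $D'\le4D$. Since $D$ is integrable, $D\to0$. Now $|\int hf^2|\le D^{1/2}\|f\|_4^2$, so for large $s$ the definition of $Y$ gives the uniform Sobolev inequality
\[
\tfrac12Y\|f\|_4^2\le\int(4|\nabla_bf|^2+f^2).
\]
For $p=4$ we can therefore absorb the last term, and $y=\int h^4$ satisfies
\[
y'\le-c\|h\|_8^4+Cy\le-cy^{3/2}/D+Cy .
\]
Since $D\lesssim D(s-1)$ on $[s-1,s]$, we get $\|h\|_4\lesssim D(s-1)^{1/2}$ on $[s-\frac12,s]$. There $h$ solves a linear equation whose potential $2(1+h)$ is bounded in $L^4$. The exponent 4 exceeds half the homogeneous dimension, so Moser's iteration gives the bound on $\sup|h|$.
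\QED

In particular $W=\ell^2(1+h)\to w_\infty$ uniformly.

\st{Lemma 2.2} {\it Either the flow converges smoothly to a form of constant curvature, or $\sup_Mv\to\infty$.}

\pf Suppose $\sup v(s_\nu)$ is bounded, where $s_\nu\to\infty$. Since $v=L^{-1}((1+h)v^3)$, a subsequence converges uniformly and in $\FS$ to a positive solution $v_\infty$ of $Lv=v^3$. The function $F$ is a polynomial on $\FS$, and its Hessian at $v_\infty$ is Fredholm. So the \L ojasiewicz-Simon inequality ([Si],[Ch]) and (\ref{grad}) give $\gamma\in(0,\frac12]$ such that $e^{1-\gamma}\lesssim D^{1/2}$ while $v$ is near $v_\infty$ in $\FS$. By the equation, this is the case while $|\log(v/v_\infty)|$ is uniformly small.

On such an interval $[s_\nu,s]$, the identity $e'=-D$ gives $\int_{s_\nu}^sD^{1/2}\lesssim e(s_\nu)^\gamma$. By Lemma 2.1, $\int_{s_\nu}^s\sup|h|$ is then as small as we like for large $\nu$. Since $(\log v)'=-h$, the solution never leaves the neighborhood, and it converges uniformly. Once $u$ is bounded above and below, all its derivatives are bounded (section 4 of [HSW]).
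\QED

\section{The bubbles}

On the Heisenberg group $\HH=\{(z,\tau)\}$, take $\theta_0=d\tau+i(z\,d\bar z-\bar z\,dz)$, $L_0=-4\Delta_b$ and $\rho=(|z|^4+\tau^2)^{1/4}$. Put
\[
V_\e=2\e\big(\tau^2+(\e^2+|z|^2)^2\big)^{-1/2},\qquad V=V_1 .
\]
Direct computation gives $L_0V_\e=V_\e^3$, $L_0\rho^{-2}=32\pi\delta_0$, and
\begin{equation}\label{const}
\int V_\e^3=64\pi\e,\qquad\int V_\e^4=16\pi^2,\qquad\int V_\e^2(\e\partial_\e V_\e)^2=4\pi^2 .
\end{equation}
We use two known facts. First, the positive solutions of $L_0f=f^3$ in $L^4(\HH)$ are the left translates of the $V_\e$ ([JL1]). Second, if $f$ is orthogonal in $L^2(V^2)$ to $V$ and to the four derivatives of this family at $V$, then
\begin{equation}\label{gap}
4\int|\nabla_bf|^2\ge5\int V^2f^2 .
\end{equation}
Indeed, the $CR$ Yamabe operator of the sphere of curvature 1 has the eigenvalues $(2p+1)(2q+1)$, $p,q\ge0$, and those five functions correspond to the eigenvalues 1 and 3 ([F],[MU]).

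We also recall $CR$ normal coordinates ([JL2], and the appendix of [CMY1]). For each $x\in M$ there are a contact form $\kappa_x^2\hat\theta$, with $\kappa_x(x)=1$ and $d\kappa_x(x)=0$, and coordinates $(z,\tau)$ centered at $x$. They can be chosen to depend smoothly on $x$ and $J$, up to rotations of $z$. In these coordinates $\rho\asymp d(x,\cdot)$, and the volume form of $\kappa_x^2\hat\theta$ is $(1+O(\rho^4))\theta_0\wedge d\theta_0$. Its $CR$ Yamabe operator $L_x=\kappa_x^{-3}L\kappa_x$ satisfies
\begin{equation}\label{normal}
L_x-L_0=\sum_j O(\rho^{j+2})P_j .
\end{equation}
Here the sum is finite, the coefficients are smooth, and $P_j$ stands for left invariant operators of weight $j$. Horizontal fields have weight 1 and $\partial_\tau$ has weight 2.

Let $LG(x,\cdot)=32\pi\delta_x$. Then $G\asymp d^{-2}$. Fix a cutoff function $\chi(\rho)$ equal to 1 near 0, and write
\[
G(x,\cdot)=\kappa_x(\chi\rho^{-2}+H_x).
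\]
By (\ref{normal}), $L_xH_x$ is bounded. Hence $H_x=m(x)+O(\rho)$ uniformly in $x$, and $m$ is continuous in $x$ and $J$.

For a parameter $\zeta=(x,\e)$ with $\e$ small, put
\[
V_\zeta=\kappa_x\chi V_\e,\qquad U=U_\zeta=L^{-1}(V_\zeta^3),\qquad b=\frac{\e}{\e^2+d(x,\cdot)^2}.
\]
Note that $\e\lesssim b$, $\int b^2\asymp\e^2|\log\e|$, and $\int b^q\asymp\e^{4-q}$ for $2<q\le4$. Let $e_1,e_2$ be a local orthonormal frame of the contact bundle and $T$ the characteristic field, all acting on $x$. On the space of parameters we use the fields
\[
X_0=\e\partial_\e,\qquad X_1=\e e_1,\qquad X_2=\e e_2,\qquad X_3=\e^2T,
\]
and the metric in which they are orthonormal.

\st{Lemma 3.1} {\it (a) We have $U\asymp b$. If $X^\alpha$ is a product of at most two of the $X_a$, then
\[
|X^\alpha U|\lesssim b,\qquad|X^\alpha(U-V_\zeta)|\lesssim\e,\qquad|X^\alpha(U^3-V_\zeta^3)|\lesssim\e b^2 .
\]
(b) At points $y$ with $d(x,y)\ge\e$, both $U$ and $X_0U$ are equal to
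\[
2\e\,G(x,y)\big(1+O(\e+\e^2d(x,y)^{-2})\big).
\]
(c) The integrals $\int U^4$ and $\int UV_\zeta^3$ are $16\pi^2+O(\e^2)$, and
\[
\int(U^3-V_\zeta^3)X_0U=128\pi\,m(x)\e^2+O(\e^3).
\]}

\pf A derivative of $V_\e$ of weight $j$ is $O(\e(\e+\rho)^{-2-j})$. So $E=LV_\zeta-V_\zeta^3$ is $O(\e)$ by (\ref{normal}). Regard $z$ and $\tau$ as functions of $x$ also. The functions $e_i\tau$ vanish on the diagonal, so $X_az=O(\e)$ and $X_a\tau=O(\e(\e+\rho))$. Thus the $X_a$ preserve bounds by powers of $\e+\rho$, and we get $|X^\alpha V_\zeta|\lesssim b$ and $|X^\alpha E|\lesssim\e$. As $U-V_\zeta=-L^{-1}E$, the upper bounds in (a) follow. The bound $U\gtrsim b$ follows from $G\gtrsim d^{-2}$, since $V_\zeta\gtrsim1/\e$ on $B(x,\e)$.

The derivatives of weight $j$ of $V_\e-2\e\rho^{-2}$ are $O(\e^3\rho^{-2-j}(\e+\rho)^{-2})$. So (\ref{normal}) gives
\[
L_x(\chi V_\e+2\e H_x)=\chi^3V_\e^3+O(\e^3(\e+\rho)^{-2}).
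\]
The same holds after applying $X_0$. The Green potential of the error is $O(\e^3|\log\e|)$. Hence
\[
U=V_\zeta+2\e\kappa_xH_x+O(\e^2),\qquad X_0U=X_0V_\zeta+2\e\kappa_xH_x+O(\e^2),
\]
which gives (b). The first claim of (c) follows from (a). Since $\int b^3\rho\lesssim\e^2$, the last integral in (c) is
\[
6\e\,m(x)\int_{\HH}V_\e^2X_0V_\e+O(\e^3)=2\e\,m(x)X_0(64\pi\e)+O(\e^3).
\]
\QED

Dilate the coordinates at $x$ by $1/\e$ and let $\e\to0$. For $\zeta'$ at bounded distance from $\zeta$, the functions $\e U_{\zeta'}$ converge, with their $X$-derivatives, to the family of translates of the $V_\lambda$. By symmetry, the matrix $\int U^2X_aU\,X_{a'}U$ converges to a positive diagonal matrix. Its first entry is $4\pi^2$.

\st{Lemma 3.2} {\it Let $\psi=L^{-1}g$ and $I=\int U|g|$. Then
\[
\int U^{4-p}|\psi|^p\lesssim I^p\quad(1\le p<2),\qquad\int U^2\psi^2\lesssim I^{6/5}\|\psi\|_4^{4/5}.
\]}

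\pf By Minkowski's inequality, the first bound follows from
\[
\int b^{4-p}d(y,\cdot)^{-2p}\lesssim b(y)^p .
\]
Put $r=\e+d(x,y)$. On $B(y,r/2)$ we have $b\asymp b(y)\asymp\e/r^2$, so this ball contributes at most $Cb(y)^{4-p}r^{4-2p}\lesssim b(y)^p$. The rest contributes at most $Cr^{-2p}\int b^{4-p}\lesssim b(y)^p$. The second bound follows from the case $p=3/2$ by H\"older's inequality.
\QED

\st{Lemma 3.3} {\it Fix $k$ and let $U_i=U_{\zeta_i}$, $1\le i\le k$. If all $\e_i$ and all $\e_i/d(x_i,x_j)$, $i\ne j$, are small, then for $f\in\FS$,
\[
\|f\|^2-3\sum_i\int U_i^2f^2\ge c\|f\|^2-C\sum_i\Big(\int U_i^3f\Big)^2-C\sum_{i,a}\Big(\int U_i^2fX_aU_i\Big)^2 .
\]}

\pf Otherwise there is a sequence with $\|f\|=1$ along which the small quantities and the integrals on the right tend to 0, while the left side has a nonpositive limit. Dilating at $\zeta_i$ gives weak limits $f_i$ on $\HH$. These satisfy $4\sum\int|\nabla_bf_i|^2\le1$ and $\int U_i^2f^2\to\int V^2f_i^2$, and (\ref{gap}) applies to each of them. Hence $1\le3\sum\int V^2f_i^2\le3/5$, a contradiction.
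\QED

\section{The motion of the bubbles}

In this section $v$ is any positive solution of (\ref{v}) with a given bound on $\|v\|_4$. For a parameter $\zeta$, put
\[
\varphi=v-U,\qquad A=\int U^2\varphi^2,\qquad I=\int U|\varphi|^3 .
\]
We will assume that $A$ and $I$ are small, but not that $\varphi$ is small. It may contain any number of other bubbles. We say that $\zeta$ is {\it adapted} to $v$ if
\begin{equation}\label{adapt}
\int(v^3-U^3)X_aU=0,\qquad a=0,1,2,3 .
\end{equation}
The left side is always $O(A^{1/2}+I)$, and its $X_{a'}$-derivative is
\[
-3\int U^2X_aU\,X_{a'}U+O(A^{1/2}+I).
\]
So if $\e+A+I$ is small at $\zeta$, there is an adapted parameter at distance $O(A^{1/2}+I)$ from $\zeta$. It is unique within a fixed distance and depends smoothly on $s$.

\st{Lemma 4.1} {\it Suppose $\zeta(s)$ is adapted and $\e+A+I$ is small. Then
\begin{gather}
A\lesssim D+\e^4+I^{6/5},\qquad|\zeta'|\lesssim\min(D^{1/2},\,\e^2+I+D),\label{A}\\
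\frac{\e'}\e=\frac{32}\pi m(x)\e^2+\frac1{4\pi^2}\int\varphi^3X_0U+o(1)(\e^2+I)+O(D),\label{mod}
\end{gather}
where $o(1)\to0$ as $\e+A+I\to0$.}

\pf Let $\psi=L^{-1}(\varphi^3)$, which carries the field of the other bubbles, and let $f=\varphi-\psi$. From $Lv=(1+h)v^3$ we get
\[
Lf-3U^2f=g:=hv^3+(U^3-V_\zeta^3)+3U^2\psi+3U\varphi^2 .
\]
We estimate the four terms by (\ref{grad}), Lemma 3.1(a), Lemma 3.2 with $p=4/3$, and the H\"older inequality $\int U^{4/3}|\varphi|^{8/3}\le I^{2/3}A^{1/3}$. This gives
\[
\|g\|_{4/3}\lesssim D^{1/2}+\e^2+I+I^{1/2}A^{1/4}.
\]
Expanding (\ref{adapt}) gives $\int U^2\varphi X_aU=O(A+I)$. Also $\int U^3|\psi|\lesssim I$ by Lemma 3.2. So $\int U^2fX_aU=O(A+I)$. Next,
\[
\int gU=\int f(V_\zeta^3-3U^3)=-2\int U^3f+O(\e^2\|f\|).
\]
Lemma 3.3 with $k=1$ now yields $\|f\|^2\lesssim\|g\|_{4/3}^2+(A+I)^2$. By Lemma 3.2, $A\lesssim\|f\|^2+I^{6/5}$. Therefore
\[
A\lesssim D+\e^4+I^{6/5}+IA^{1/2}+A^2,
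\]
and the last two terms can be absorbed. This is the first bound in (\ref{A}).

Put $B_a=\int(v^3-Lv)X_aU$. By (\ref{grad}), $B_a=O(D^{1/2})$. Since $LX_aU=X_a(V_\zeta^3)$, we can also write
\[
B_a=\int(U^3-V_\zeta^3)X_aU+\int\varphi\,X_a(U^3-V_\zeta^3)+\int(3U\varphi^2+\varphi^3)X_aU .
\]
The first integral is $O(\e^2)$. The second is at most $C\e\|b\|_2A^{1/2}\lesssim\e^3+A$. Thus $|B_a|\lesssim\e^2+I+D$. By Lemma 3.1(c),
\[
B_0=128\pi\,m(x)\e^2+\int\varphi^3X_0U+O(\e^3+A).
\]
Finally write $\zeta'=\sum\xi_aX_a$, so that $\xi_0=\e'/\e$. Differentiating (\ref{adapt}) and using (\ref{v}), we get
\[
B_a=\sum_{a'}\Big(\int U^2X_aU\,X_{a'}U+o(1)\Big)\xi_{a'} .
\]
The matrix is asymptotically diagonal with first entry $4\pi^2$. The remaining claims follow.
\QED

We now consider several bubbles of comparable size. We call
\[
v=S+\Phi,\qquad S=U_1+\dots+U_k,
\]
a {\it $k$-bubble decomposition} if the $\zeta_i$ are adapted, all $\e_i$ are comparable to one number $\e$, and the quantities $\e$, $\e/d(x_i,x_j)$ and $\|\Phi\|$ are small. Constants may depend on $k$ and on the bound for the ratios $\e_i/\e$. The symbol $o(1)$ tends to zero with the small quantities. Put
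\[
\eta_{ij}=\eta_{ji}=\int V_{\zeta_i}^3U_j\asymp\int U_i^3U_j\asymp\frac{\e^2}{d(x_i,x_j)^2},\qquad\eta=\e^2+\sum_{i<j}\eta_{ij}.
\]
Since $\varphi_i=\Phi+\sum_{j\ne i}U_j$, Lemma 3.2 gives
\begin{equation}\label{AI}
\|U_iU_j\|_2^2\lesssim\eta^{6/5}\ \ (i\ne j),\qquad A_i\lesssim\eta^{6/5}+\|\Phi\|^2,\qquad I_i\lesssim\eta+\|\Phi\|^3 .
\end{equation}
These bounds do not use (\ref{adapt}). So any $v$ close in $\FS$ to such a sum $S$ has a $k$-bubble decomposition.

\st{Lemma 4.2} {\it For a $k$-bubble decomposition,
\begin{equation}\label{energy}
F(v)-4\pi^2k+c\eta\le C(\e^2+D).
\end{equation}
Suppose in addition that the distances $d(x_i,x_j)$ are bounded below. Write $x=(x_1,\dots,x_k)$ and $\vec\e=(\e_1,\dots,\e_k)$. Then, with $|x'|$ measured in any Riemannian metric,
\begin{equation}\label{ode}
\frac{\e_i'}{\e_i}=\frac{32}\pi\,\e_i\,(\MM(x)\vec\e\,)_i+o(\e^2)+O(D),\qquad|x'|\lesssim\e^3+\e D .
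\end{equation}}

\pf We have $L\Phi=hv^3+(v^3-S^3)+(S^3-\sum V_{\zeta_i}^3)$. By (\ref{AI}) and Lemma 3.1(a), the last term is $O(\eta^{3/5})$ in $L^{4/3}$. The middle term is $O(\|S\Phi\|_2+\|\Phi\|^3)$ in $L^{4/3}$. By (\ref{A}) and (\ref{AI}),
\[
\|U_i\Phi\|_2^2\lesssim A_i+\eta^{6/5}\lesssim D+\eta^{6/5}+\|\Phi\|^{18/5}.
\]
Hence
\begin{equation}\label{Phi}
\|\Phi\|^2\lesssim D+\eta^{6/5}.
\end{equation}
Expanding $F$ at $v$ and using (\ref{grad}), we get $F(v)=F(S)+O(D+\|\Phi\|^2)$. Also $\int U_i^3U_j=\eta_{ij}+O(\e^2)$. So Lemma 3.1(c) and (\ref{AI}) give
\begin{equation}\label{FS}
F(S)=4\pi^2k-\sum_{i<j}\eta_{ij}+O(\e^2+\eta^{6/5}).
\end{equation}
This proves (\ref{energy}).

If the points are separated, then $\eta\asymp\e^2$, and $I_i\lesssim\e^2+D$ by (\ref{AI}) and (\ref{Phi}). For $j\ne i$ we have $U_iU_j^2\lesssim\e b_j^2+\e^2b_i$, so $\|U_iU_j^2\|_{4/3}\lesssim\e^2$. For distinct $i,j,l$ we have $\int U_iU_j^2U_l=o(\e^2)$. Therefore
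\[
\int\varphi_i^3X_0U_i=\sum_{j\ne i}\int U_j^3X_0U_i+O(\e^2\|\Phi\|+\|\Phi\|^3)+o(\e^2).
\]
By (\ref{const}) and Lemma 3.1(b), the $j$-th integral is $128\pi\e_i\e_jG(x_i,x_j)+o(\e^2)$. Now (\ref{ode}) follows from Lemma 4.1 and (\ref{Phi}), since $|x_i'|\lesssim\e|\zeta_i'|$.
\QED

\section{The Harnack inequality: Proof of Theorems A and B}

By Lemma 2.2 we may assume $N(s)=\sup_Mv\to\infty$. Take any sequence of times tending to infinity and any sequence of points, and dilate at these points by a factor comparable to $N$. The rescaled functions are bounded, they are bounded in $L^4$, and $h\to0$ uniformly. By subelliptic estimates, a subsequence converges locally uniformly to zero or to a translate of some $V_\lambda$. If the limit at the parameter $\zeta$ is $V$ itself, then $A+I\to0$. This is because the $L^4$ norm of $U$ outside $B(x,R\e)$ is small for large $R$.

We first single out the highest bubble. Fix a small $\sigma>0$. Let $\mathcal B(s)$ be the set of adapted parameters with $A+I\le\sigma$ and $\e N\le3$.

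\st{Lemma 5.1} {\it For large $s$, the set $\mathcal B(s)$ is compact and nonempty, and $A+I\to0$ uniformly on it as $s\to\infty$. Let $\e(s)$ be the minimum of $\e$ on $\mathcal B(s)$. Then $\e(s)N(s)\to2$. Locally, $\e(s)$ is the minimum of the scales of finitely many smooth curves of adapted parameters.}

\pf If $\e N$ is small, then $A$ is close to $16\pi^2$. So $\e\asymp1/N$ on $\mathcal B(s)$, and this set is compact. Consider a sequence of its elements with $s\to\infty$. Since $A\le\sigma$, the rescaled limit is a bubble close to $V$. The equations (\ref{adapt}) pass to the limit, so by local uniqueness the limit is $V$. Thus $A+I\to0$ and $\e v(x)\to2$, whence $\e N\ge2-o(1)$.

On the other hand, the limit at a maximum point of $v$, with the scale $2/N$, is $V$. So there is an adapted parameter with $A+I\to0$ and $\e N\to2$. The last claim follows from compactness and the implicit function theorem.
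\QED

Our Harnack quantity is
\[
Z(s)=\frac1{\e(s)}\int v^3 .
\]

\st{Lemma 5.2} {\it For almost all large $s$,
\begin{equation}\label{key}
\frac{\e'}\e\ge(cZ-C)\e^2-CD,\qquad\Big|\frac{\e'}\e\Big|\lesssim D^{1/2}.
\end{equation}}

\pf Apply Lemma 4.1 to a minimizing parameter. By Lemma 3.1(b), there is $R$ such that $X_0U\ge cU$ outside $B(x,R\e)$. Inside this ball $|\varphi|\lesssim U$, because $v\le3/\e$. Where $\varphi<0$ we also have $|\varphi|\le U$. Hence $\int\varphi^3X_0U\ge cI-CA$. Then (\ref{A}) and (\ref{mod}) give $\e'/\e\ge cI-C\e^2-CD$. Finally $U\gtrsim\e$ and $\int U^3\lesssim\e$, so
\[
I\ge c\e\int|\varphi|^3\ge c\e^2Z-C\e^2 .
\]
The second bound in (\ref{key}) is contained in (\ref{A}).
\QED

\st{Lemma 5.3} {\it Suppose $Z$ is bounded along a sequence of times tending to infinity. Along a subsequence, $v$ has a $k$-bubble decomposition with $\e_i\asymp\e(s)$, $\e/d(x_i,x_j)\to0$ and $\|\Phi\|\to0$. Here $16\pi^2k=w_\infty^2$. Outside the balls $B(x_i,R\e)$, the supremum of $\e v$ tends to zero as $s\to\infty$ and then $R\to\infty$.}

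\pf Passing to subsequences, choose as many sequences of points $x_i$ as possible with $\liminf\e v(x_i)>0$ and $d(x_i,x_j)/\e\to\infty$. Each gives a bubble $U_i$ of scale comparable to $\e$, which uses up $16\pi^2$ of $\int v^4$. So the process stops, and maximality gives the last claim. The integral of $v^4$ outside the balls is at most $Z$ times the supremum of $\e v$ there. Hence $v-S\to0$ in $L^4$. Then $L(v-S)\to0$ in $L^{4/3}$, so $v-S\to0$ in $\FS$. Also $w_\infty^2=\lim\int v^4=16\pi^2k$. It remains to replace the parameters by the nearby adapted ones.
\QED

\noindent{\bf Proof of Theorem A}: Choose $K$ with $cK-C\ge1$ in (\ref{key}). Call a time {\it good} if $Z\le K$ and $D\le\e^2$. The good times form a closed set. At almost every other large time,
\begin{equation}\label{bad}
(\log\e)'\ge-CD,\qquad\e^2\lesssim D^{1/2}.
\end{equation}
Indeed, if $Z>K$, then (\ref{key}) gives $\e^2-CD\le\e'/\e\lesssim D^{1/2}$. If $D>\e^2$, both bounds are immediate. Since $\e\to0$ and $D$ is integrable, (\ref{bad}) shows that there are arbitrarily large good times.

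At large good times, Lemma 5.3 and (\ref{energy}) give $e+c\eta\lesssim\e^2$. The constants are uniform, since every sequence of such times has a subsequence along which this holds. As $e\ge0$, we conclude that
\begin{equation}\label{good}
e\lesssim\e^2,\qquad d(x_i,x_j)\gtrsim1\qquad\mbox{at large good times.}
\end{equation}

Now let $s$ be any large time, and let $s_0\le s$ be the last good time. By (\ref{bad}), on $[s_0,s]$ we have $\e\ge\e(s_0)/2$ and hence $D^{1/2}\gtrsim\e(s_0)^2$ almost everywhere. Therefore
\[
\int_{s_0}^sD^{1/2}\lesssim\frac1{\e(s_0)^2}\int_{s_0}^sD\le\frac{e(s_0)}{\e(s_0)^2}\lesssim1 .
\]
By Lemma 2.1, $\int_{s_0}^s\sup|h|\lesssim1$. Since $(\log v)'=-h$, we obtain
\begin{equation}\label{compare}
v(\cdot,s)\asymp v(\cdot,s_0)\quad\mbox{on }M .
\end{equation}
Thus $Z$ is bounded for all large $s$. From $v=L^{-1}((1+h)v^3)$ we get $\inf v\lesssim\int v\lesssim\int v^3\lesssim1/N$. This is the first inequality in (\ref{harnack}).

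By (\ref{key}), $(\e^{-2})'\le C+CD\e^{-2}$. Gronwall's inequality gives
\begin{equation}\label{upper}
\e^{-2}\lesssim s .
\end{equation}
Since $s\sim w_\infty t$, this is the second inequality in (\ref{harnack}).
\QED

\noindent{\bf Proof of Theorem B}: As $Z$ is bounded, Lemma 5.3 applies to every sequence of times. So $v$ has a $k$-bubble decomposition for all large $s$, with $\|\Phi\|\to0$ and $w_\infty=4\pi\sqrt k$. By (\ref{compare}), $v(s)\gtrsim1/\e$ at each of the $k$ centers of the time $s_0$. So each of these lies within $O(\e)$ of a center of the time $s$. By (\ref{good}), the centers are therefore separated at all large times. By local uniqueness, the $\zeta_i(s)$ can be labelled so as to be smooth in $s$, and they satisfy (\ref{ode}).

Let $p$ be a limit point of $x(s)$, and $\lambda$ the largest eigenvalue of $\MM(p)$. The off-diagonal entries are positive, so $\lambda$ has a positive eigenvector $q$. Put $\Lambda=\sum q_i/\e_i\asymp1/\e$. Given $\sigma>0$, there is a neighborhood $\NN$ of $p$ such that, for large $s$ with $x(s)\in\NN$, (\ref{ode}) gives
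\begin{equation}\label{Lambda}
\Big|(\log\Lambda)'+\frac{32\lambda}{\pi\Lambda}\sum_iq_i\e_i\Big|\le\sigma\e^2+CD .
\end{equation}

Suppose $\lambda\ne0$. Multiply $\Lambda$ by $\exp(\pm C\int_s^\infty D)$, with the sign of $\lambda$, to get $\tilde\Lambda$. For small $\sigma$, the derivative $(1/\tilde\Lambda)'$ has the sign of $\lambda$ and absolute value at least $c\e^3$. By (\ref{ode}), the distance travelled by $x$ in $\NN$ after a time $s_1$ is then at most $C\sup_{s\ge s_1}\e$. Choosing $s_1$ large with $x(s_1)$ close to $p$, we see that $x$ never leaves $\NN$ and converges to $p$. If $\lambda>0$, then $1/\tilde\Lambda$ increases, which contradicts $\e\to0$. So $\lambda<0$ and $(\tilde\Lambda^2)'\ge c$. With (\ref{upper}), this gives $\e\asymp s^{-1/2}$.

To find the exact rate, put $y_i=\sqrt s\,\e_i/2$ and $r=\log s$. Then $y$ stays in a compact subset of the positive orthant, and (\ref{ode}) reads
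\[
\frac{dy_i}{dr}=y_i^2\,\partial_i\Psi(y)+o(1)+O(sD),\qquad\Psi(y)=\frac12\sum_i\log y_i+\frac{64}\pi\langle\MM(p)y,y\rangle .
\]
The last error is integrable in $r$. The function $\Psi$ is strictly concave, and it tends to $-\infty$ at the boundary of the orthant and at infinity. So it has exactly one critical point $\beta$, which is its maximum and solves (\ref{beta}). Away from $\beta$, the function $\Psi(y)$ increases at a definite rate, up to the integrable error. Hence $y\to\beta$. The maximum of $v$ near $p_i$ is $(2+o(1))/\e_i$. Since $u=v/\ell$ and $s\sim\ell^2t$, the solution is of type (ii).

It remains to treat the case where $\lambda=0$ at every limit point. We must show $\e^{-2}=o(s)$. Suppose instead that $\e(s_\nu)^{-2}\ge\gamma s_\nu$ with $\gamma>0$, $s_\nu\to\infty$ and $x(s_\nu)\to p$. By (\ref{Lambda}), $|(\Lambda^2)'|\le C\sigma+CD\Lambda^2$ while $x\in\NN$. Take $\sigma$ much smaller than $\gamma$, fix $\gamma_1\in(0,1)$, and go backward from $s_\nu$ to $\gamma_1s_\nu$. As long as $x\in\NN$, we have $\Lambda^2\ge c\gamma s_\nu$, with $c$ independent of $\gamma_1$. Then $x$ moves by $O(s_\nu^{-1/2})$, so it does stay in $\NN$. For small $\gamma_1$, this contradicts (\ref{upper}) at the time $\gamma_1s_\nu$. So the solution is of type (iii).
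\QED

\section{Prescribing the points: Proof of Theorems C and D}

Let $\MM(p)$ be negative definite, with largest eigenvalue $\lambda<0$ and positive eigenvector $q$. Put $K=2\max q_i/\min q_i$. We work with solutions of (\ref{v}) having a $k$-bubble decomposition in which $x$ lies in a small neighborhood $\NN$ of $p$, and the numbers $r_i=\e_i/q_i$ satisfy $\max r_i/\min r_i\le3K$. We take $\NN$, $\e$ and $\|\Phi\|$ so small that (\ref{ode}) and (\ref{Lambda}) hold with errors as small as needed below.

The unstable directions are the amplitudes of the bubbles. We measure them by
\[
\mu_i=\int v^3U_i-\frac14\int U_i^4-12\pi^2 .
\]

\st{Lemma 6.1} {\it In this situation,
\begin{gather}
\mu'=2\mu+O(\|\Phi\|^2+\e^2),\label{mu}\\
c\|\Phi\|^2-C|\mu|^2-C\e^2\le F(v)-4\pi^2k\le C(\|\Phi\|^2+\e^2).\label{trap}
\end{gather}}

\pf Put $\hat\mu_i=\int U_i^3\Phi$. By (\ref{AI}) and Lemma 3.1, the following hold up to errors $O(\|\Phi\|^2+\e^2)$:
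\[
\int v^3U_i=16\pi^2+3\hat\mu_i,\qquad\int vV_{\zeta_i}^3=16\pi^2+\hat\mu_i,\qquad\mu_i=3\hat\mu_i .
\]
The equations (\ref{adapt}) say that $\mu_i$ is stationary in $\zeta_i$. So $\mu_i'=3\int v^3U_i-3\int vV_{\zeta_i}^3$, which gives (\ref{mu}).

We saw in the proof of Lemma 4.2 that $\|LS-S^3\|_{4/3}\lesssim\eta^{3/5}\lesssim\e$. Expanding $F$ at $S$ and using (\ref{FS}) and (\ref{AI}), we get
\[
F(v)=4\pi^2k+\frac12\Big(\|\Phi\|^2-3\sum_i\int U_i^2\Phi^2\Big)+O(\e^2+\e\|\Phi\|)+o(\|\Phi\|^2).
\]
By (\ref{adapt}) and (\ref{AI}), $\int U_i^2\Phi X_aU_i=O(\|\Phi\|^2+\e^2)$. Now Lemma 3.3 gives (\ref{trap}).
\QED

Fix a small closed coordinate ball $\mathcal P\subset\NN$ centered at $p$. Choose $\gamma>0$ small, and then $\varrho>0$ much smaller. For $y\in\mathcal P$ and $\alpha\in\mathbb R^k$ with $|\alpha|\le\gamma$, consider the initial data
\begin{equation}\label{data}
v_0=\sum_i(1+\alpha_i)\tilde U_i,\qquad\|\tilde U_i-U_{(y_i,\varrho q_i)}\|\le\gamma^2,
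\end{equation}
with $\tilde U_i$ smooth and positive. The adapted parameters lie at distance $O(\gamma)$ from $(y_i,\varrho q_i)$. Since $\mu_i$ is stationary there,
\begin{equation}\label{init}
\|\Phi(0)\|\lesssim\gamma,\qquad x(0)=y+O(\varrho),\qquad\mu(0)=48\pi^2\alpha+O(\gamma^2).
\end{equation}
Let $s^*\in[0,\infty]$ be the first time at which $|\mu|\ge\gamma$.

\st{Lemma 6.2} {\it Up to the time $s^*$, the solution exists and stays in the situation above. For $s\le s_1\le s^*$,
\begin{equation}\label{drift}
\e(s)+|x(s_1)-x(s)|\lesssim(\varrho^{-2}+s)^{-1/2}.
\end{equation}
Moreover $s^*$ depends continuously on the initial data.}

\pf Consider an interval $[0,s]\subset[0,s^*]$ on which the assumptions hold and $\e\le\gamma$. Since $F$ decreases, (\ref{trap}) and (\ref{init}) give
\[
\|\Phi\|\lesssim\gamma,\qquad\int_0^sD\lesssim\gamma^2 .
\]
Suppose $r_i$ is the largest and $r_j$ the smallest of the $r_l$. The off-diagonal entries are positive, so $(\MM(p)\vec\e\,)_i\le\lambda\e_i$ and $(\MM(p)\vec\e\,)_j\ge\lambda\e_j$. If $r_i/r_j\ge K$, then $\e_i\ge2\e_j$, and (\ref{ode}) gives $(\log(r_i/r_j))'\le CD$. So the ratio stays below $2K$.

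By (\ref{Lambda}), $\tilde\Lambda=\Lambda\exp(C\int_0^sD)$ satisfies $(\tilde\Lambda^2)'\ge c$. This bounds $\e$ as in (\ref{drift}), and then (\ref{ode}) bounds the motion of $x$. All the assumptions have been strictly improved, so they hold up to $s^*$.

When $|\mu|=\gamma$, (\ref{mu}) gives $\mu\cdot\mu'\ge2\gamma^2-C\gamma^3>0$. So the exit is transversal, and $s^*$ is continuous.
\QED

\noindent{\bf Proof of Theorem C}: Take $\tilde U_i=U_{(y_i,\varrho q_i)}$ in (\ref{data}). For an integer $n$, put $s_n=\min(n,s^*)$ and consider the continuous map
\[
(\alpha,y)\longmapsto(\mu(s_n),\,x(s_n)-p)
\]
on $\{|\alpha|\le\gamma\}\times\mathcal P$. If $|\alpha|=\gamma$, then $s^*=0$ and $\mu\cdot\alpha>0$ by (\ref{init}). If $y\in\partial\mathcal P$, then $(x(s_n)-p)\cdot(y-p)>0$ by (\ref{init}) and (\ref{drift}). So on the boundary, the map is homotopic to $(\alpha,y-p)$ through maps without zeros. Hence it has a zero $(\alpha_n,y_n)$.

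For these data, $s^*>n$ and $x(n)=p$. By (\ref{drift}), $|x(s)-p|\lesssim(\varrho^{-2}+s)^{-1/2}$ for $s\le n$. A limit point of $(\alpha_n,y_n)$ therefore gives a solution with $s^*=\infty$, $\e\to0$ and $x(s)\to p$. After normalizing its volume, we get a divergent solution of (\ref{flow}) which concentrates at the points $p_i$. By Theorem B it is of type (ii).

Now suppose a solution is of type (ii) with $k=1$. Take $q=1$. At a large time, a multiple of $u$ is within $\gamma^2/2$ of $U_{(y,\varrho)}$, with $y\in\mathcal P$ and $\varrho$ as small as we like. For nearby initial forms, the corresponding function $\tilde U_1$ satisfies (\ref{data}). Repeating the argument in the single variable $\alpha$, we find $\alpha$ such that $(1+\alpha)\tilde U_1$ has $s^*=\infty$. The factor $1+\alpha$ does not affect the normalized flow. So these nearby forms also give solutions of type (ii) with $k=1$.
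\QED

\noindent{\bf Proof of Theorem D}: In cases (ii) and (iii) the diagonal entries $m(p_i)$ are nonpositive. So $m>0$ forces convergence. The second assertion is Theorem C with $k=1$. The conditions $Y>0$ and $m>0$ are open in $J$. It remains to show that if $m(x)=0$, then small perturbations of $J$ can make $m(x)$ negative.

On $M\setminus\{x\}$, the form $\tilde\theta=G(x,\cdot)^2\hat\theta$ is complete and has zero curvature. Let $J_r$ be a deformation of $J$ supported in a compact subset of $M\setminus\{x\}$, with $\partial_rJ_r=2E$ at $r=0$. Differentiating $L_rG_r(x,\cdot)=32\pi\delta_x$ gives
\[
32\pi\,\partial_rm(x)=-\int G(x,\cdot)\,(\partial_rL_r)G(x,\cdot)=-\int\partial_rW(J_r,\tilde\theta)\;\tilde\theta\wedge d\tilde\theta .
\]
By [CL], $\partial_rW$ is a divergence minus $2\,{\rm Re}(A_{11}E_{\bar1\bar1})$, where $A_{11}$ is the torsion of $\tilde\theta$. So we can decrease $m(x)$ unless $A_{11}\equiv0$.

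If $A_{11}\equiv0$, then $M\setminus\{x\}$ is a quotient of $(\HH,\theta_0)$ by a group acting freely and properly. Large balls of $\tilde\theta$ have volume at least $cr^4$, so this group is finite. A finite group of automorphisms of $(\HH,\theta_0)$ has a fixed point, so the group is trivial. Hence $M$ is spherical and simply connected, and is the standard sphere. The standard sphere is a limit of Rossi spheres, which have negative mass by [CMY2].
\QED

\section{Examples with many blow-up points}

The Rossi spheres near the standard one have $Y>0$ and negative mass at every point ([CMY2]). By Theorem C, each of their points is the blow-up point of a solution of type (ii). In this section we produce solutions with any number of blow-up points.

\st{Proposition 7.1} {\it For every $k$, the standard contact 3-sphere carries a $CR$ structure with $Y>0$ and a configuration of $k$ points at which $\MM$ is negative definite.}

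\pf Let $J$ be such a Rossi structure, and fix two points $p\ne q$. After a contact diffeomorphism, we may assume that $J$ agrees with the standard structure at the point $q$. The deformation tensor is then $O(d(q,\cdot))$. Cut it off so that it vanishes on $B(q,r)$ and is unchanged outside $B(q,2r)$.

For the standard contact form, this changes the Levi form by $O(r)$. It changes the curvature by $O(1/r)$ on $B(q,2r)$, hence by $O(r)$ in $L^2$. So the new operators $L_r$ converge to $L$ in norm, as maps from $\FS$ to its dual. The difference of the Green functions with pole $p$ is $-L_r^{-1}(L_r-L)G(p,\cdot)$. It tends to zero in $\FS$, and $L$ annihilates it near $p$, so its value at $p$ tends to zero. Thus for small $r$ we still have $Y>0$ and $m(p)<0$.

Apply the Cayley transform with $q$ at infinity. We get a structure on $(\HH,\theta_0)$ which is standard outside a compact set $\mathcal K\ni p$. Its quadratic form satisfies $\int fLf\ge c\|f\|_4^2$, and its mass $m_0$ at $p$ is negative. Now place $k$ left translates of $\mathcal K$ at mutual distances at least $R$, and use the standard structure elsewhere. This extends smoothly to $S^3$. Call the resulting operator $L_R$, and the copies of $p$ the points $p_i$.

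Choose $\chi_0^2+\dots+\chi_k^2=1$ such that, for $j\ge1$, $\chi_j$ equals 1 on the $j$-th copy and vanishes beyond distance $R/3$ from it. With logarithmic cutoffs, $\|\nabla_b\chi_j\|_4\to0$ as $R\to\infty$. For large $R$ and compactly supported $f$,
\[
\int fL_Rf=\sum_j\int\chi_jf\,L_R(\chi_jf)-4\sum_j\int|\nabla_b\chi_j|^2f^2\ge\frac c2\|f\|_4^2 .
\]
A point has zero capacity, so $Y>0$.

Let $G_i$ be the Green function with pole $p_i$ for the $i$-th copy alone. On the other copies, $G_i$ and its derivatives are $O(R^{-2})$. So $L_R(G_R(p_i,\cdot)-G_i)$ is $O(R^{-2})$ and is supported on those copies. By the last inequality and local estimates, $G_R(p_i,\cdot)-G_i=O(R^{-2})$ near every $p_j$. Take for $\hat\theta$ a contact form on $S^3$ which equals $\theta_0$ near all the copies. Then $\MM=m_0\,{\rm Id}+O(R^{-2})$, which is negative definite for large $R$.
\QED

\end{document}
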